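# Rectifiability from the topology of tangent spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a subset of a complete metric space with $\mathcal H^n(E)<\infty$ and positive lower density almost everywhere. Bate proved that $E$ is $n$-rectifiable if, at almost every point, its tangent spaces are uniformly bi-Lipschitz to $\mathbb R^n$. We show that it suffices that they be homeomorphic to $\mathbb R^n$. More generally, it suffices that they be acyclic below degree $n$ and that one of them have topological dimension at least $n$. It also suffices that each of them contain a quasisymmetric copy of $\mathbb R^n$. These criteria follow from a structure theorem for tangents of purely unrectifiable sets.

## 1. Introduction

Throughout, $n\ge1$, $X$ is a complete metric space, $E\subset X$ is $\mathcal H^n$-measurable with $\mathcal H^n(E)<\infty$, and $\mu=\mathcal H^n|_E$. Replacing $X$ by $\overline E$, we assume that $X$ is separable. Closed and open balls are written $B(x,r)$ and $U(x,r)$, and
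$$\Theta_*(x)=\liminf_{r\to0}r^{-n}\mu(B(x,r)).$$
We give $\mathbb R^n$ the supremum norm $|\cdot|$, write $Q(p,t)$ for its closed balls, and write $\mathcal L$ for Lebesgue measure. Topological dimension is denoted by $\dim$.

A *tangent* at $x$ is a limit $(Y,\nu,y)$ of the pointed metric measure spaces
$$X_{x,r}=(X,d/r,r^{-n}\mu,x)$$
along a sequence $r\to0$, in the sense of [Ba] (see §2). We always take $Y=\operatorname{spt}\nu$. The set of tangents at $x$ is $\operatorname{Tan}(x)$.

### Known results

Suppose that $\Theta_*>0$ almost everywhere. In Euclidean space, Marstrand [Mar] and Mattila [Mat] proved that $E$ is $n$-rectifiable if at almost every point all tangents are $n$-planes. The best criteria of this kind that I know in metric spaces are the following.

* **Bate [Ba, Theorem 1.2].** $E$ is $n$-rectifiable if for almost every $x$ there is $\lambda_x$ such that every tangent at $x$ is $\lambda_x$-bi-Lipschitz homeomorphic to $\mathbb R^n$. Conversely, by work of Kirchheim [Ki], at almost every point a rectifiable set has positive density and a unique tangent, which is an $n$-dimensional normed space.
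* **Bate–Valentine [BV].** For $n=1$, it suffices that at almost every point all tangents be connected.

Related topological results need further hypotheses. David and Kleiner [DK] treat measures whose tangents are topological planes and which also have two independent Alberti representations. The results of [GD] and [BW] that involve topology impose it on the set itself. Here the set may be totally disconnected.

### New results

**Definition.** Let $Y$ be a proper metric space. A Lipschitz map $f:Y\to\mathbb R^n$ is an *asymptotic chart* if there are $A<\infty$ and a nondecreasing function $h\geq 0$, with $h(T)=o(T)$ as $T\to\infty$, such that
$$d(u,v)\le A|f(u)-f(v)|+h(|f(u)|),\qquad \operatorname{dist}(q,f(Y))\le h(|q|)\tag{1.1}$$
for all $u,v\in Y$ and $q\in\mathbb R^n$. We call $Y$ *perforated* if it has an asymptotic chart that is not surjective.

Thus a perforated space looks like $\mathbb R^n$ at infinity but has a hole. Asymptotic charts are sublinear bi-Lipschitz equivalences in the sense of [Co]. They are proper. They remain asymptotic charts after multiplication by a positive constant or addition of a bounded Lipschitz map.

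**Theorem A.** *Suppose that $\Theta_*>0$ $\mu$-almost everywhere, and let $P\subset E$ be measurable and purely $n$-unrectifiable. Then for almost every $x\in P$, either every tangent at $x$ has topological dimension at most $n-1$, or some tangent at $x$ is perforated.*

Call $(Y,y)$ *$(\lambda,\varepsilon)$-flat* if there is a map $\phi:Q(0,\lambda)\to Y$, not necessarily continuous, with $\phi(0)=y$ and
$$\lambda^{-1}|v-w|-\varepsilon\le d(\phi(v),\phi(w))\le\lambda|v-w|+\varepsilon,$$
such that every point of $B(y,1)$ is within $\varepsilon$ of some $\phi(v)$.

**Theorem B.** *There are constants $\varepsilon(n,\lambda)>0$ with the following property. The set $E$ is $n$-rectifiable if and only if, for almost every $x\in E$, we have $\Theta_*(x)>0$ and at least one of the following holds.*

1. *Some tangent at $x$ has dimension at least $n$, and none is perforated.*
2. *Every tangent at $x$ is homeomorphic to $\mathbb R^n$.*
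3. *Some tangent at $x$ has dimension at least $n$, and there is a field $\mathbb F$ such that the reduced Čech cohomology over $\mathbb F$ of every tangent at $x$ vanishes in degrees $0,\dots,n-1$.*
4. *Every tangent at $x$ contains a quasisymmetric (for example, bi-Lipschitz) image of $\mathbb R^n$.*
5. *For some $\lambda\ge1$, every tangent at $x$ is $(\lambda,\varepsilon(n,\lambda))$-flat.*

*If $E$ is $n$-rectifiable, all five hold almost everywhere.*

Each of the five criteria contains Bate's. Criteria 2 and 3 are purely topological, and criterion 3 with $n=1$ is the theorem of Bate and Valentine. In criterion 4 the copy of $\mathbb R^n$ need not fill the tangent or pass through the base point, and its distortion need not be uniform. Criterion 5 allows a fixed error that does not depend on the density.

Section 6 shows that, for every $n$, the degree $n-1$ cannot be omitted from criterion 3, and $\mathbb R^n$ cannot be replaced by a half-space in criterion 4.

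### Method

We minimise, over all tangents, the ratio of measure to the volume that a $1$-Lipschitz map covers in a topologically essential way. Minimisers are bi-Lipschitz (§3). We then start at a scale where $E$ is close to a minimiser and stop at the first cubes where bi-Lipschitz control fails. If no tangent is perforated, the blow-up at a typical stopping cube is again a minimiser, which is a contradiction (§4).

The use of stable values and blow-ups in §3 adapts ideas of Bonk and Kleiner [BK], who build on work of David and Semmes. Stopping-time comparisons of measure with image volume go back to David [Da]. One-sided approximation by planes was studied for Ahlfors regular Euclidean sets in [DS]. The self-improvement of acyclicity in §5 extends that of connectedness in [BV].

The proof of Theorem A uses only the basic convergence theory from [Ba]. It does not use the Hölder surface construction, the perturbation theorem, or Alberti representations.

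## 2. Tangents

We use the following facts from [Ba, Propositions 2.13, 2.20, 5.3, Corollary 4.13, Remark 4.14].

Consider complete separable pointed metric spaces carrying measures that are finite on bounded sets, up to measure-preserving pointed isometry of supports. They form a complete separable metric space $\mathbb M$. A sequence converges in $\mathbb M$ if and only if it embeds isometrically, together with its limit, in a complete separable space $Z$ so that the base points converge and the measures converge against bounded continuous functions of bounded support. One may arrange that all base points coincide.

The upper $n$-density of $\mu$ is finite almost everywhere. If also $\Theta_*>0$ almost everywhere, then $\{X_{x,r}:0<r\le1\}$ is precompact for almost every $x$. (Bate divides by $\mu(B(x,r))$ instead of $r^n$. At these points the ratio stays in a compact subset of $(0,\infty)$, so the underlying tangent spaces are the same.)

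**Lemma 2.1.** *Let $\nu_j\to\nu$ in $Z$ and $Y=\operatorname{spt}\nu$. Let $A_j\subset Z$ be closed sets with $\nu_j(W\setminus A_j)\to0$ for every ball $W$. Suppose that, for some $0<a\le b$ and $R_j\to\infty$,*
$$at^n\le\nu_j(B(z,t))\le bt^n\qquad(z\in A_j,\ 0<t\le R_j).$$

1. *Every point of $Y$ is a limit of points $z_j\in A_j$, and every bounded sequence $z_j\in A_j$ subconverges to a point of $Y$. We write $A_j\to Y$.*
2. *The space $Y$ is proper, and*
$$at^n\le\nu(B(z,t))\le bt^n\qquad(z\in Y,\ t>0).\tag{2.1}$$
3. *Let $f_j:A_j\to\mathbb R^n$ be $1$-Lipschitz and bounded along some bounded sequence. Their $1$-Lipschitz extensions to $Z$ subconverge pointwise to a map $f$. Along that subsequence, for bounded open $V\subset Z$ and open $D\subset\mathbb R^n$,*
$$\nu(V\cap f^{-1}D)\le\liminf_j\nu_j(A_j\cap V\cap f_j^{-1}D).$$

*Proof.* Since $\nu_j|_{A_j}\to\nu$, each neighbourhood of a point of $Y$ eventually meets $A_j$. Now let $z_j\in A_j$ be bounded and let $t>0$. Prokhorov's theorem gives a compact $C$ with $\nu_j(B(z_j,t)\setminus C)<at^n$ for all $j$. Hence $B(z_j,t)$ meets $C$ for large $j$, and $\{z_j\}$ is totally bounded. The bounds on measures of balls pass to any limit point. This proves 1 and (2.1). The space $Y$ is complete and doubling, hence proper.

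The convergence in 3 follows from the McShane and Arzelà–Ascoli theorems. Each compact subset of $V\cap f^{-1}D$ has a neighbourhood contained in $V\cap f_j^{-1}D$ for all large $j$. This gives the inequality. ∎

A *regular family* is a nonempty compact set $\mathcal T\subset\mathbb M$ whose members satisfy (2.1) with common constants, and which is closed under moving the base point and under the rescalings $(Y,d,\nu,y)\mapsto(Y,d/t,t^{-n}\nu,y)$. Lemma 2.1 applies to convergent sequences in $\mathcal T$, with $A_j=Y_j$.

**Lemma 2.2.** *Suppose that $\Theta_*>0$ almost everywhere. Any measurable $P\subset E$ is covered, up to a null set, by countably many compact sets $K\subset P$ with the following properties.*

1. *There are $a,b,r_0>0$ with $ar^n\le\mu(B(x,r))\le br^n$ for $x\in K$ and $0<r\le r_0$.*
2. *If $x_j\in K$, $x_j\to x$ and $r_j\to0$, then $X_{x_j,r_j}$ subconverges to a member of $\operatorname{Tan}(x)$.*
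3. *For almost every $x\in K$, we have $\mu(B(x,r)\setminus K)=o(r^n)$ and $\operatorname{Tan}(x)$ is a regular family.*

*Proof.* Property 1 is the usual decomposition by density bounds.

The space $X_{x,r}$ depends continuously on $x\in\operatorname{spt}\mu$. It also depends continuously on $r$, as one sees by embedding $X$ in a separable Banach space and dilating about $x$. On a Borel set of full measure, the closure $\mathcal A_k(x)$ of $\{X_{x,r}:r\le1/k\}$ is compact. It is a Hausdorff limit of finite sets obtained from fixed rational radii. Thus $\mathcal A_k$ is a Borel map into the separable space of compact subsets of $\mathbb M$.

The sets $\mathcal A_k(x)$ decrease to $\operatorname{Tan}(x)$, so they converge to it in Hausdorff distance. By the theorems of Egorov and Lusin, we can choose the sets $K$ so that on each of them this convergence is uniform and $\operatorname{Tan}$ is continuous. This gives 2.

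The first part of 3 is the density theorem for Hausdorff measure. Fix a point $x$ where it holds. The set $\operatorname{Tan}(x)$ is compact and closed under rescaling. If $X_{x,r_j}\to(Y,\nu,y)$, then Lemma 2.1 applies to the copies of $K$ and gives (2.1). It also shows that any $z\in Y$ is a limit of copies of points $x_j\in K$. Then $x_j\to x$ and $X_{x_j,r_j}\to(Y,\nu,z)$, so $(Y,\nu,z)\in\operatorname{Tan}(x)$ by 2. ∎

## 3. The extremal density

Let $Y$ be proper, $V\subset Y$ bounded and open, and $f:Y\to\mathbb R^n$ continuous. Call $p$ *essential for $(f,V)$* if $p\notin f(\partial V)$ and every continuous $g:Y\to\mathbb R^n$ equal to $f$ outside $V$ takes the value $p$ in $V$.

**Lemma 3.1.** *Let $p$ be essential for $(f,V)$.*

1. *If $f'$ is continuous and $|(f'-p')-(f-p)|<|f-p|$ on $\partial V$, then $p'$ is essential for $(f',V)$. In particular, the essential values form an open set.*
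2. *If $V\cap f^{-1}(p)$ is finite, it contains a point $z$ such that $p$ is essential for $(f,U(z,t))$ for all small $t$.*

*Proof.* For 1, assume $p=p'=0$, and let $g=f'$ outside $V$. Then $|g-f|<|f|$ on an open neighbourhood $N$ of $\partial V$. Take a continuous $\chi:Y\to[0,1]$ equal to $1$ on the compact set $V\setminus N$ and to $0$ outside $V$. The map $f+\chi(g-f)$ has a zero in $V$. This zero is not in $N$, so it is a zero of $g$.

If 2 fails, choose about the points of the fibre balls in $V$, with disjoint closures, on each of which $p$ is not essential. Modifying $f$ in each ball removes the value $p$ from $V$, a contradiction. ∎

Fix a regular family $\mathcal T$ and define
$$\theta=\inf\frac{\nu(V\cap f^{-1}D)}{\mathcal L(D)}.\tag{3.1}$$
The infimum runs over $(Y,\nu,y)\in\mathcal T$, $1$-Lipschitz maps $f:Y\to\mathbb R^n$, bounded open sets $V\subset Y$, and open cubes $D$ all of whose points are essential for $(f,V)$. Cubes are always parallel to the axes.

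We use the following theorem [HW, Theorem VI 4]: a separable metric space has dimension at most $n-1$ if and only if every continuous map from a closed subset to $S^{n-1}$ extends to the whole space.

**Lemma 3.2.** *If some $Y\in\mathcal T$ has $\dim Y\ge n$, then $\theta<\infty$.*

*Proof.* By the countable sum theorem, $B=B(y,R)$ has dimension at least $n$ for large $R$. Choose $R$ so that $\Sigma=B\setminus U(y,R)$ is $\nu$-null, and hence $\mathcal H^n$-null by (2.1). There are a closed set $C\subset B$ and a continuous map $e:C\to\partial Q(0,1)$ with no extension to $B$.

Choose a Lipschitz map $f:Y\to\mathbb R^n$ with $|f-e|<1/2$ on $C$. Since $f(\Sigma)$ is null, we can add a small constant so that also $0\notin f(\Sigma)$. Put $V=U(y,R)\setminus C$. Then $f$ has no zero on $B\setminus V\supset\partial V$.

Suppose that $g=f$ outside $V$ and $g$ has no zero in $V$. Then $g$ has no zero in $B$. Using Tietze's theorem and a cutoff, extend $(e-f)|_C$ to a map $e'$ with $|e'|<|g|$ on $B$. Then $(g+e')/|g+e'|$ extends $e$, a contradiction.

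So $0$ is essential for $(f,V)$. Multiply $f$ by a constant to make it $1$-Lipschitz, and apply Lemma 3.1(1). ∎

Assume from now on that $\theta<\infty$, and put $L=1+3\cdot4^n\theta/a$. We will use the following observation for $1$-Lipschitz $f$ and open $V$:
$$\nu(V\cap f^{-1}Q(p,t))=O(t^n)\text{ as }t\to0\quad\Longrightarrow\quad V\cap f^{-1}(p)\text{ is finite}.\tag{3.2}$$
Indeed, $N$ points of the fibre contribute at least $Nat^n$ for small $t$.

Call a continuous map $f:Y\to\mathbb R^n$ *stably onto* if it is proper and every continuous map equal to $f$ outside a compact set is surjective.

**Proposition 3.3 (rigidity).** *Let $(Y,\nu,y)\in\mathcal T$, and let $f:Y\to\mathbb R^n$ be $1$-Lipschitz and stably onto. Then $f_\#\nu\ge\theta\mathcal L$. If $\nu(f^{-1}D)\le\theta\mathcal L(D)$ for an open cube $D$, then $f:f^{-1}D\to D$ is a bijection with $L$-Lipschitz inverse.*

*Proof.* For any open cube $D$ and any open ball $V\supset f^{-1}\overline D$, all points of $D$ are essential for $(f,V)$. So $f_\#\nu\ge\theta\mathcal L$ on open cubes, hence on open sets, and hence on Borel sets.

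Under the additional hypothesis, $f_\#\nu=\theta\mathcal L$ on $D$. Let $p\in D$. Its fibre is finite by (3.2). By Lemma 3.1 there are $z$, $t$ and an open cube $D'$ with $p\in D'\subset D$ such that $B(z,t)\cap f^{-1}(p)=\{z\}$ and all points of $D'$ are essential for $(f,U(z,t))$. By (3.1),
$$\nu(U(z,t)\cap f^{-1}D')\ge\theta\mathcal L(D')=\nu(f^{-1}D').$$
The open set $f^{-1}D'\setminus B(z,t)$ is therefore null, and so empty. Hence $f^{-1}(p)=\{z\}$. Being proper, $f:f^{-1}D\to D$ is a homeomorphism.

Suppose that $Q(p,2t)\subset D$. The set $\Gamma=f^{-1}Q(p,t)$ is compact and connected. With $N=\lfloor\operatorname{diam}\Gamma/(3t)\rfloor$, it contains points at distances $0,3t,\dots,3Nt$ from one of its points. The balls of radius $t$ about them are disjoint and lie in $f^{-1}Q(p,2t)$. Thus $(N+1)at^n\le\theta(4t)^n$, which gives $\operatorname{diam}\Gamma\le Lt$. So the inverse is locally $L$-Lipschitz, and hence $L$-Lipschitz on the convex set $D$. ∎

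**Proposition 3.4.** *There are $(Y,\nu,y)\in\mathcal T$ and a $1$-Lipschitz bijection $f:Y\to\mathbb R^n$ with $L$-Lipschitz inverse such that $f(y)=0$ and $f_\#\nu=\theta\mathcal L$.*

*Proof.* Choose data $(Y_j,\nu_j,f_j,V_j,D_j)$ in (3.1) with ratio less than $\theta+1/j$, and put $\sigma_j=(f_j)_\#(\nu_j|_{V_j})$. The differentiation theorem gives $p_j\in D_j$ and $c_j<\theta+1/j$ with
$$|\sigma_j-c_j\mathcal L|(Q(p_j,t))=o(t^n)\qquad(t\to0).$$
By (3.2), Lemma 3.1(2) provides a point $y_j\in V_j\cap f_j^{-1}(p_j)$. Take it as base point, rescale by a sufficiently small $t_j$, and replace $f_j$ by $(f_j-p_j)/t_j$. Then $f_j(y_j)=0$, the value $0$ is essential for $(f_j,U(y_j,R))$ whenever $R\le j$, and
$$\nu_j(U(y_j,j)\cap f_j^{-1}D)\le(\theta+1/j)\mathcal L(D)+1/j$$
for all Borel sets $D$.

Pass to a limit $(Y,\nu,y,f)$ in a common space $Z$, with $y_j=y$. Lemma 2.1 gives $f_\#\nu\le\theta\mathcal L$. This forces $f$ to be proper, since otherwise infinitely many disjoint unit balls would map into one bounded set.

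Let $g:Y\to\mathbb R^n$ be continuous and equal to $f$ outside a compact set, and let $q\in\mathbb R^n$. Extend $g$ continuously to $Z$. Choose $R$ so that $g=f$ and $|f|>|q|$ on $Y\setminus U(y,R)$. Since $Y_j\to Y$, for large $j$ we have
$$|g-q-f_j|<|f_j|\quad\text{on }\{z\in Y_j:d(z,y)=R\}.$$
By Lemma 3.1(1), $g$ takes the value $q$ in $Y_j\cap U(y,R)$. Passing to the limit, it takes this value in $Y$. So $f$ is stably onto, and Proposition 3.3 applies to every open cube. ∎

**Lemma 3.5.** *If $Y$ is not perforated, every asymptotic chart $f$ of $Y$ is stably onto.*

*Proof.* Suppose that a continuous $g$ equals $f$ outside a compact set and omits $q$. Since $g$ is proper, it omits a neighbourhood of $q$. Approximating $g-f$ uniformly by a bounded Lipschitz map gives an asymptotic chart that omits $q$. ∎

## 4. Proof of Theorem A

Take $K\subset P$ from Lemma 2.2 and $x\in K$ as in part 3 of that lemma. Put $\mathcal T=\operatorname{Tan}(x)$. Suppose, for a contradiction, that some member of $\mathcal T$ has dimension at least $n$ and none is perforated. Let $\theta$ and $L$ be as in §3.

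Let $(Y_0,\nu_0,y_0)$ and $F:Y_0\to\mathbb R^n$ be given by Proposition 3.4. Realise a convergence $X_{x,r_j}\to(Y_0,\nu_0,y_0)$ in a space $Z$, with all base points equal to $y_0$. Let $\mu_j$ and $K_j$ be the copies of $r_j^{-n}\mu$ and $K$, so that $K_j\to Y_0$.

Extend $F$ to a $1$-Lipschitz map on $Z$, and set
$$B=B(y_0,10L),\qquad E_j=K_j\cap B,\qquad\rho_j=F_\#(\mu_j|_{E_j}),\qquad\beta_j=F_\#(\mu_j|_{B\setminus K_j}).$$
With $Q_0=[0,1)^n$, we have
$$\beta_j(\mathbb R^n)\to0,\qquad\limsup_j\rho_j(Q_0)\le\nu_0(B\cap F^{-1}\overline{Q_0})\le\theta.\tag{4.1}$$

### Step 1. Stopping cubes

Dyadic cubes $Q$ and their concentric dilates are taken half-open, and $\ell(Q)$ is the side length. For a given $j$, call a dyadic cube $Q\subset Q_0$ *good* if
$$F(E_j)\cap Q\ne\emptyset\quad\text{and}\quad\operatorname{diam}\big(E_j\cap F^{-1}(3Q)\big)\le4L\ell(Q).$$
Thus, if $u,v\in E_j$ and $F(u)$ lies in a good cube of side $t$, then
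$$|F(u)-F(v)|\le t\quad\Longrightarrow\quad d(u,v)\le4Lt.\tag{4.2}$$

Let $\mathcal S_j$ be the family of maximal dyadic subcubes of $Q_0$ that are not good. Since $K_j\to Y_0$ and $F|_{Y_0}$ has an $L$-Lipschitz inverse, each fixed cube is good for large $j$. Hence the largest side length in $\mathcal S_j$ tends to $0$. We discard finitely many $j$ so that $Q_0$ is good. Since $y_0\in E_j$, we then have $E_j\cap F^{-1}Q_0\subset B(y_0,4L)$.

Let $G_j=Q_0\setminus\bigcup\mathcal S_j$. Every dyadic subcube of $Q_0$ meeting $G_j$ is good. By compactness $G_j\subset F(E_j)$, and by (4.2) the map $F:E_j\cap F^{-1}G_j\to G_j$ has an $8L$-Lipschitz inverse. As $K$ is purely unrectifiable, $\mathcal H^n(E_j\cap F^{-1}G_j)=0$. Therefore
$$\mathcal L(G_j)=\rho_j(G_j)=0.\tag{4.3}$$
For $p\in Q_0\setminus G_j$, let $S_j(p)$ be the member of $\mathcal S_j$ containing $p$.

### Step 2. Typical points

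Put $w(t)=t^{-1/2}(1+t)^{-n}$ and
$$W_j(p)=\sum_{S\in\mathcal S_j\cup\{Q_0\}}w\left(\frac{\operatorname{dist}(p,\partial S)}{\ell(S)}\right).$$
The term indexed by $S$ has integral $c_n\mathcal L(S)$ over $\mathbb R^n$, where $c_n<\infty$. The cubes of $\mathcal S_j$ are disjoint, so $\int W_j\le2c_n$.

Write $M\sigma(p)=\sup_{t>0}t^{-n}\sigma(Q(p,t))$. By (4.1) and the weak maximal inequality, there are $\varepsilon_j\to0$ with $\mathcal L\{M\beta_j>\varepsilon_j\}\to0$. For $\Lambda>0$ define
$$\Omega_j(\Lambda)=\{p\in Q_0\setminus G_j:\ W_j(p)\le\Lambda,\ M\beta_j(p)\le\varepsilon_j\}.$$
Then
$$\limsup_j\mathcal L(Q_0\setminus\Omega_j(\Lambda))\le2c_n/\Lambda.\tag{4.4}$$

Let $\kappa=w^{-1}(\Lambda)>0$. For $p\in\Omega_j(\Lambda)$ and $s=\ell(S_j(p))$, the bound on $W_j(p)$ gives the following.

* **(a)** $\operatorname{dist}(p,\partial Q_0)\ge\kappa$.
* **(b)** For each integer $k\ge1$, at most $\Lambda/w(k)$ cubes $S\in\mathcal S_j$ satisfy $\operatorname{dist}(p,\partial S)\le k\ell(S)$.
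* **(c)** If $T\ge1$ and $S\in\mathcal S_j$ meets $Q(p,Ts)$, then $\kappa\ell(S)\le\operatorname{dist}(p,\partial S)\le Ts$.

### Step 3. Blowing up at typical stopping cubes

Fix $\Lambda$, and let $p_j\in\Omega_j(\Lambda)$ along any subsequence. Put $s_j=\ell(S_j(p_j))$, so that $s_j\to0$. The parent of $S_j(p_j)$ is good, so it contains $F(u_j)$ for some $u_j\in E_j$. Put $f_j=(F-p_j)/s_j$. Then $|f_j(u_j)|\le2$.

**Claim.** *Along a further subsequence, $(\operatorname{spt}\mu_j,d/s_j,s_j^{-n}\mu_j,u_j)$ converges to some $(Y,\nu,y)\in\mathcal T$, the copies of $E_j$ converge to $Y$, and $f_j$ converges to a $1$-Lipschitz map $f$ that is stably onto. For open $D\subset\mathbb R^n$,*
$$\theta\mathcal L(D)\le\nu(f^{-1}D)\le\liminf_j s_j^{-n}\rho_j(p_j+s_jD).\tag{4.5}$$

*Proof.* These spaces are $X_{x_j,r_js_j}$ for points $x_j\in K$ with $d(x_j,x)\le4Lr_j$. Lemma 2.2(2) gives a limit in $\mathcal T$. For fixed $R$ and large $j$ we have $B(u_j,Rs_j)\subset B$, so
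$$\mu_j(B(u_j,Rs_j)\setminus E_j)\le\beta_j(Q(p_j,(R+2)s_j))\le\varepsilon_j(R+2)^ns_j^n.$$
Lemma 2.1 now gives $E_j\to Y$, the limit $f$, and the second inequality in (4.5). By Lemma 3.5 and Proposition 3.3, it remains to show that $f$ is an asymptotic chart.

For each $k$, list the ratios $\ell(S)/s_j$ of the cubes counted in (b) at $p_j$. Pass to a diagonal subsequence such that, for every $k$, this list eventually has constant length and each entry converges in $[0,\infty]$. Let $C_k\ge1$ be larger than all the finite limits.

Fix $k$ and $T\ge2$, and put $H=C_k+T/k$. Let $j$ be large. By (a), $Q(p_j,Ts_j)\subset Q_0$. Consider a cube $S\in\mathcal S_j$ meeting $Q(p_j,Ts_j)$. If it is not counted in (b), then (c) gives $\ell(S)<Ts_j/k$. If it is counted, then $\ell(S)/s_j\le T/\kappa$ by (c). Its entry is therefore not one that tends to infinity, and $\ell(S)\le C_ks_j$. Consequently,
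$$\text{every dyadic }Q\subset Q_0\text{ that meets }Q(p_j,Ts_j)\text{ and has }\ell(Q)>Hs_j\text{ is good.}\tag{4.6}$$

Let $v_j,v_j'\in E_j$, with $|f_j(v_j)|\le T$ and $f_j(v_j')$ bounded. Put $m_j=\max\{|f_j(v_j)-f_j(v_j')|,H\}$. For large $j$, (4.6) lets us apply (4.2) with the dyadic number $t\in(m_js_j,2m_js_j]$. This gives
$$d(v_j,v_j')/s_j\le8Lm_j.\tag{4.7}$$
In the limit, $d(u,v)\le8L|f(u)-f(v)|+8LH$ for all $u,v\in Y$ with $|f(u)|<T$.

If $|q|\le T$, then (4.6) also gives $v_j'\in E_j$ with $|f_j(v_j')-q|\le2H$. By (4.7) with $v_j=u_j$, these points form a bounded sequence after rescaling. Hence $\operatorname{dist}(q,f(Y))\le2H$.

Thus (1.1) holds with $A=8L$ and
$$h(T)=8L\inf_k\big(C_k+(T+2)/k\big)=o(T).\qquad∎$$

### Step 4. There is no excess mass

Fix an integer $m\ge0$. Divide each $S\in\mathcal S_j$ into dyadic cubes of side $2^{-m}\ell(S)$, and call the resulting family $\mathcal I_j$. Define $g_j=\rho_j(I)/\mathcal L(I)$ on each $I\in\mathcal I_j$. We show that
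$$\int_{Q_0}|g_j-\theta|\,d\mathcal L\to0.\tag{4.8}$$

First, $\liminf_j\inf_{\Omega_j(\Lambda)}g_j\ge\theta$ for every $\Lambda$. Otherwise there are $\delta>0$ and, along a subsequence, points $p_j\in\Omega_j(\Lambda)$ with $g_j(p_j)\le\theta-\delta$. Apply the Claim, and let $I_j\in\mathcal I_j$ contain $p_j$. The cubes $(I_j-p_j)/s_j$ subconverge to a cube $I$ of side $2^{-m}$. For open $D$ compactly contained in the interior of $I$, (4.5) gives $\theta\mathcal L(D)\le(\theta-\delta)\mathcal L(I)$. This fails when $D$ nearly fills $I$.

Using (4.4) and letting $\Lambda\to\infty$, we obtain $\int_{Q_0}(\theta-g_j)_+\to0$. By (4.3) and (4.1), also $\int_{Q_0}g_j=\rho_j(Q_0)\le\theta+o(1)$. Together these prove (4.8).

### Step 5. The contradiction

Take $\Lambda=8c_n$ and choose $m\geq 0$ with $2^m\ge3/\kappa$. By (4.4), (4.8) and the weak maximal inequality, there are $p_j\in\Omega_j(\Lambda)$ with
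$$M\big(|g_j-\theta|\,\mathcal L|_{Q_0}\big)(p_j)\to0.$$
Write $S_j=S_j(p_j)$. For large $j$ we have $5S_j\subset Q(p_j,3s_j)\subset Q_0$. By (c), each member of $\mathcal I_j$ meeting $5S_j$ has side at most $s_j$, and so lies in $5S_j$. Hence, by (4.3),
$$\rho_j(5S_j)=\int_{5S_j}g_j\,d\mathcal L\le(\theta+o(1))\mathcal L(5S_j).$$

Apply the Claim, and pass to a subsequence along which $(S_j-p_j)/s_j$ converges to a closed unit cube $S$. Let $D$ be the interior of $5S$. Applying (4.5) to an exhaustion of $D$ gives $\nu(f^{-1}D)\le\theta\mathcal L(D)$. By Proposition 3.3, $f:f^{-1}D\to D$ is a bijection with $L$-Lipschitz inverse.

The centre of $S$ lies in $f(Y)$, so $F(E_j)$ meets $S_j$ for large $j$. Since the parent of $S_j$ is good, $E_j\cap F^{-1}(3S_j)\subset B(u_j,8Ls_j)$. After rescaling, any sequence of points of these sets therefore subconverges to a point of $Y\cap f^{-1}(3S)$. That set has diameter at most $3L$. Hence
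$$\operatorname{diam}\big(E_j\cap F^{-1}(3S_j)\big)\le4Ls_j$$
for large $j$. So $S_j$ is good, contradicting $S_j\in\mathcal S_j$. This proves Theorem A. ∎

## 5. Proof of Theorem B

If $E$ is rectifiable, then at almost every point the density is positive and the only tangent is an $n$-dimensional normed space [Ba, Theorem 1.2]. So conditions 2–5 hold almost everywhere.

Conversely, suppose that $\Theta_*>0$ and condition 1 hold almost everywhere. By Theorem A the purely unrectifiable part of $E$ is null, so $E$ is rectifiable.

Condition 2 implies condition 3. By Lemma 2.2, it remains to prove that each of 3, 4 and 5 implies 1 when $\mathcal T=\operatorname{Tan}(x)$ is a regular family.

### 5.1. Condition 4 implies condition 1

Let $\phi:\mathbb R^n\to Y$ be a quasisymmetric embedding. This means that, for some homeomorphism $\eta$ of $[0,\infty)$,
$$d(\phi(u),\phi(v))\le\eta\left(\frac{|u-v|}{|u-w|}\right)d(\phi(u),\phi(w))\qquad(u\ne w).$$
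Clearly $\dim Y\ge n$. Taking $u=0$ and fixing $v\neq0$ shows that $\phi$ is proper.

Let $f$ be an asymptotic chart of $Y$. Then $\Phi=f\circ\phi$ is proper. Put $r(v)=d(\phi(v),\phi(0))$. If $\Phi(v)=\Phi(-tv)$ for some $v\neq 0$ and $t\in[0,1]$, then (1.1) gives
$$r(v)\le\eta(1)\,d(\phi(v),\phi(-tv))\le\eta(1)\,h\big(|\Phi(0)|+\operatorname{Lip}(f)\,r(v)\big).$$
This is impossible for large $|v|$.

So on every large sphere, $\Phi(v)-\Phi(-tv)$ is a nonvanishing homotopy from $\Phi-\Phi(0)$ to an odd map. By Borsuk's theorem the proper map $\Phi$ has odd degree. Hence $\Phi$, and therefore $f$, is surjective.

### 5.2. Subdivision of chains

Fix a field $\mathbb F$. A *$t$-fine $k$-simplex* in $Y$ is an ordered $(k+1)$-tuple of points with diameter at most $t$. These simplices span a chain complex $C^t_*(Y)$ over $\mathbb F$, with the usual boundary, augmented by $C^t_{-1}=\mathbb F$. All cycles and homology groups are reduced, and all chain maps preserve the augmentation. A chain *lies in* a set if its vertices do.

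Suppose that $c$ is a $t$-fine cycle and that a map $\alpha$ moves each vertex by at most $s$. The *prism operator*
$$(z_0,\dots,z_k)\mapsto\sum_i(-1)^i(z_0,\dots,z_i,\alpha z_i,\dots,\alpha z_k)$$
shows that $c-\alpha c$ bounds a $(t+2s)$-fine chain using only the vertices of $c$ and their images.

We consider two properties of $\mathcal T$.

* $\operatorname{Sub}(k,C)$: for all $Y\in\mathcal T$ and $t,\delta>0$, there is a chain map $\mathsf S:C^t_{\le k}(Y)\to C^\delta_{\le k}(Y)$ such that each vertex of $\mathsf S\sigma$ is within $Ct$ of a vertex of $\sigma$.
* $\operatorname{Fill}(k,\eta,R)$, where $R\ge1$: there is $\delta>0$ such that, for all $(Y,\nu,y)\in\mathcal T$, every $\delta$-fine $k$-cycle in $B(y,1)$ bounds an $\eta$-fine chain in $B(y,R)$.

The identity map shows that $\operatorname{Sub}(0,0)$ holds.

**Lemma 5.1.** *$\operatorname{Sub}(k,C)$ and $\operatorname{Fill}(k,\frac1{2C+2},R)$ imply $\operatorname{Sub}(k+1,2R(C+1))$.*

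*Proof.* Let $\delta$ come from $\operatorname{Fill}$, and put $r=(C+1)t$. Choose $\mathsf S$ on $C^t_{\le k}$ with values of fineness $\min\{\delta r,t/2\}$.

Let $\sigma$ be a $t$-fine $(k+1)$-simplex with a vertex $y$. Then $\mathsf S\partial\sigma$ is a $\delta r$-fine cycle in $B(y,r)$. By the invariance of $\mathcal T$, it bounds a $t/2$-fine chain in $B(y,Rr)$. Define $\mathsf S\sigma$ to be such a chain.

We obtain a chain map $C^t_{\le k+1}\to C^{t/2}_{\le k+1}$ with displacement at most $R(C+1)t$. Compose these maps for $t,t/2,t/4,\dots$ until the required fineness is reached. ∎

**Lemma 5.2.** *Assume $\operatorname{Sub}(n,C)$. Let $Y\in\mathcal T$, let $f:Y\to\mathbb R^n$ be $\lambda$-Lipschitz, and let $s,\tau,T>0$ satisfy $(\lambda C+1)s\le T/2$. Suppose that a map $\phi:Q(0,T)\to Y$ satisfies*
$$|f(\phi(v))-v|\le s,\qquad d(\phi(v),\phi(w))\le s\ \text{ whenever }|v-w|\le\tau.$$
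*Then every continuous $g:Y\to\mathbb R^n$ equal to $f$ on $\{|f|\ge T/2\}$ has a zero.*

*Proof.* Suppose not. Triangulate $Q(0,T)$ with mesh at most $\tau$, order the vertices, and let $c$ be the fundamental chain. Let $N$ be the closed $Cs$-neighbourhood of the images of the vertices under $\phi$. Since $N$ is compact, there is $\delta>0$ such that $g$ sends each subset of $N$ of diameter at most $\delta$ to a set whose convex hull misses $0$.

Apply $\phi$, then $\mathsf S:C^s_{\le n}\to C^\delta_{\le n}$, and then send each tuple $(z_0,\dots,z_k)$ to the affine simplex $[g(z_0),\dots,g(z_k)]$. This defines a chain map $\Psi$ from the triangulation to the singular chains of $\mathbb R^n\setminus\{0\}$.

Let $\sigma$ be a simplex of $\partial Q(0,T)$ and $z$ a vertex of $\mathsf S\phi\sigma$. Then $\operatorname{dist}(f(z),\sigma)\le(\lambda C+1)s\le T/2$, so $g(z)=f(z)$. Thus both $\sigma$ and $\Psi\sigma$ lie in the closed $T/2$-neighbourhood of $\sigma$, which is convex and misses $0$.

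By the acyclic carrier theorem, $\partial c$ is homologous in $\mathbb R^n\setminus\{0\}$ to $\Psi\partial c=\partial\Psi c$. But $\partial c$ generates $\widetilde H_{n-1}(\mathbb R^n\setminus\{0\};\mathbb F)$, a contradiction. ∎

**Corollary 5.3.** *If $\operatorname{Sub}(n,C)$ holds for some $C$, no member of $\mathcal T$ is perforated.*

*Proof.* Let $f$ be an asymptotic chart. For $v\in Q(0,T)$, choose $\phi(v)$ with $|f(\phi(v))-v|\le h(T)$. If $|v-w|\le1$, then
$$d(\phi(v),\phi(w))\le A(1+2h(T))+h(T+h(T))=o(T).$$
For large $T$, Lemma 5.2 with $g=f$ shows that $f$ has a zero. Apply this to $f-q$ for each $q\in\mathbb R^n$. ∎

### 5.3. Condition 3 implies condition 1

By Lemma 5.1 and Corollary 5.3, it suffices to show that for each $k\le n-1$ and $\eta>0$, $\operatorname{Fill}(k,\eta,R)$ holds for some $R$.

On metric spaces, Čech cohomology agrees with Alexander–Spanier cohomology [Sp, Chapter 6]. The cochains of the latter are functions on tuples, modulo those that vanish on all tuples lying in a member of some open cover.

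*A single space.* Fix $(Y,\nu,y)\in\mathcal T$. Let $H_\delta\subset\widetilde H_k(C^{\eta/2}_*(Y))$ consist of the classes of $\delta$-fine cycles in $B(y,2)$. Let $N\subset B(y,2)$ be a finite $\eta/6$-net. For $\delta\le\eta/6$, an $\eta/2$-fine prism in $B(y,2)$ joins each such cycle to a cycle in $N$. So the spaces $H_\delta$ are finite-dimensional. They decrease as $\delta\downarrow0$, so they equal a fixed space $H$ for small $\delta$.

Any linear functional on $\widetilde H_k(C^{\eta/2}_*(Y))$ is represented by a cochain $\omega$ that vanishes on boundaries of $\eta/2$-fine simplices. Extended by zero to all tuples, $\omega$ is an Alexander–Spanier cocycle. By hypothesis, it agrees with a coboundary (a constant, if $k=0$) on all tuples lying in a member of some open cover. By the Lebesgue number lemma, $\omega$ vanishes on all sufficiently fine cycles in $B(y,2)$. Hence $H=0$.

The cycles in $N$ that bound $\eta/2$-fine chains form a finite-dimensional space, so they all bound within one ball. We conclude that there are $\delta>0$ and $R\geq 2$, depending on $(Y,y)$, such that every $\delta$-fine $k$-cycle in $B(y,2)$ bounds an $\eta/2$-fine chain in $B(y,R)$.

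*Uniformity.* Suppose that $\operatorname{Fill}(k,\eta,j)$ fails for every $j$. Then there are $(Y_j,\nu_j,y_j)\in\mathcal T$ and $1/j$-fine cycles $c_j$ in $B(y_j,1)$ that bound no $\eta$-fine chain in $B(y_j,j)$. Pass to a limit $(Y,\nu,y)$ in a common space, with $y_j=y$, and take $\delta,R$ for this limit.

By Lemma 2.1 there are maps
$$\alpha_j:Y_j\cap B(y,1)\to Y,\qquad\alpha_j':Y\cap B(y,R)\to Y_j$$
whose displacements tend uniformly to $0$. For large $j$, the cycle $\alpha_jc_j$ bounds an $\eta/2$-fine chain in $Y\cap B(y,R)$. Apply $\alpha_j'$ to this chain and add the prism between $c_j$ and $\alpha_j'\alpha_jc_j$. The result is an $\eta$-fine filling of $c_j$ in $Y_j\cap B(y,R+1)$, a contradiction.

### 5.4. Condition 5 implies condition 1

Define $C_0=0$, $C_{k+1}=2(\lambda^2+1)(C_k+1)$, and
$$\varepsilon=\varepsilon(n,\lambda)=\frac1{12\lambda^2(C_n+1)}.$$
Let $\phi$ witness the flatness of $(Y,y)$. Choose $\psi:B(y,1)\to Q(0,\lambda)$ with $d(\phi\psi z,z)\le\varepsilon$.

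If $c$ is an $\varepsilon$-fine cycle in $B(y,1)$, then $\psi c$ is $4\lambda\varepsilon$-fine. Contracting the cube linearly in small steps and summing prisms shows that $\psi c$ bounds a $5\lambda\varepsilon$-fine chain in the cube. Apply $\phi$ and add the prism between $c$ and $\phi\psi c$. This proves $\operatorname{Fill}(k,6\lambda^2\varepsilon,\lambda^2+1)$ for all $k$. Lemma 5.1 gives $\operatorname{Sub}(n,C_n)$, so no tangent is perforated.

It remains to show that $\dim Y\ge n$. Define $f=(f_1,\dots,f_n)$ by
$$f_i(z)=\inf_{v\in Q(0,\lambda)}\big(v_i+\lambda d(z,\phi(v))\big).$$
Then $f$ is $\lambda$-Lipschitz and $|f(\phi(v))-v|\le\lambda\varepsilon$. So Lemma 5.2 applies with $T=\lambda$, $s=2\lambda\varepsilon$ and $\tau=\varepsilon$.

If $\dim Y\le n-1$, the restriction of $f$ to $\{|f|=T/2\}$ extends to a continuous map from $\{|f|\le T/2\}$ into $\partial Q(0,T/2)$. Gluing this extension to $f$ gives a map with no zero, contradicting Lemma 5.2. This completes the proof of Theorem B. ∎

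## 6. Sharpness

The following construction is a variant of the slit carpet of [Me].

**Proposition 6.1.** *For every $n\ge1$ there is a compact, Ahlfors $n$-regular, purely $n$-unrectifiable space with the following property. At almost every point, each tangent contains an isometric half-space of $\mathbb R^n$ and is either contractible or homotopy equivalent to $S^{n-1}$.*

In particular, these tangents all have dimension at least $n$ and vanishing reduced cohomology in degrees at most $n-2$.

*Proof.* **The model.** Let $\psi(v)=(1-|v|)_+\mathbf 1_{\{v_n>0\}}$, and let $Y_*\subset\ell_\infty^{n+1}$ be the closure of its graph. It consists of two isometric half-spaces, glued along the complement of an open cube in their boundary hyperplane. Hence $Y_*\simeq S^{n-1}$.

Consider a pointed limit of the dilates $t_j(Y_*-y_j)$, where $y_j\in Y_*$. If $t_j$ is bounded or $y_j\to\infty$, the limit is $\mathbb R^n$ or a dilate of $Y_*$. In the remaining case we may assume that $t_j\to\infty$ and $y_j$ converges. Write $Y_*$ as a finite union of convex polyhedra. Along a subsequence, those within $O(1/t_j)$ of $y_j$ all contain $\lim y_j$. By Hoffman's error bound for linear inequalities, they have a common point within $O(1/t_j)$ of $y_j$. So the limit is star-shaped. In every case the limit contains a half-space, since each point of $Y_*$ lies in one.

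**The space.** Put $N_k=\lceil(k+1)^{1/n}\rceil$, $\ell_1=1$ and $\ell_{k+1}=\ell_k/(2N_k)$. Let $c$ run over the centres of the grid cubes of side $\ell_k$ in $[0,1]^n$, and set
$$\psi_k(v)=\sum_c\ell_{k+1}\,\psi\big((v-c)/\ell_{k+1}\big).$$
The *slits of generation $k$* are the sets $Q(c,\ell_{k+1})\cap\{v_n=c_n\}$. They lie in grid hyperplanes of all later generations. The function $\psi_k$ is $1$-Lipschitz on convex sets that miss them. Let $E\subset\ell_\infty$ be the closure of the graph of $(\psi_k)_k$ over the points lying on no grid hyperplane. It is compact because $0\le\psi_k\le\ell_{k+1}$.

Let $\ell_{k+1}\le r<\ell_k$. On the open upper or lower half of a cube of generation $k$, the functions $\psi_1,\dots,\psi_k$ are $1$-Lipschitz, and the later ones take values in $[0,r]$. So the lift of $\mathcal L$ gives each ball of radius $r$ centred on the graph a measure between $(r/2)^n$ and $(2r)^n$. Thus $E$ is Ahlfors regular, and by Lemma 2.1 its tangents are its pointed Gromov–Hausdorff blow-ups.

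**Its tangents.** A slit of generation $k$ is at distance at least $(N_k-1)\ell_{k+1}$ from every other slit of generation at most $k$. Fix $v$ on no grid hyperplane. The least generation of a slit meeting $Q(v,\sqrt r)$ tends to infinity as $r\to0$. Hence, if $R(r)\to\infty$ slowly enough, the cube $Q(v,rR(r))$ meets at most one slit whose generation satisfies $\ell_{k+1}\ge r/R(r)$.

Over this cube, the coordinates with $\ell_{k+1}<r/R(r)$ change distances by $o(r)$. All but at most one of the other coordinates are $1$-Lipschitz and do not change distances at all. So every tangent over $v$ is $\mathbb R^n$ or a pointed limit of dilates of $Y_*$, and has the stated properties.

Finally, the events $v\in\bigcup_cQ(c,\ell_{k+1})$ are independent, with probabilities $N_k^{-n}$ whose sum diverges. By the Borel–Cantelli lemma, almost every $v$ lies in infinitely many of them. Blowing up at the corresponding scales $\ell_{k+1}$ gives the tangent $Y_*$. At almost every point of a rectifiable subset, every tangent of $E$ is a normed space [Ba, Theorem 1.2 and Corollary 5.7]. So $E$ is purely unrectifiable. ∎
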